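\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{Positive Bakry--\'Emery Ricci curvature on the K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the K3 surface carries a Riemannian metric $g$ and a smooth function $f$ with $\Ric_g+\nabla^2f>0$, and that the existence of such a pair on a closed four-manifold is preserved under connected sum with K3.

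This yields closed simply connected four-manifolds with positive Bakry--\'Emery Ricci curvature and no metric of nonnegative scalar curvature. It answers a question of Wei and Wylie in dimension four, the lowest dimension in which a closed counterexample can exist. It also shows that every closed simply connected smooth four-manifold which is non-spin or satisfies the $11/8$-inequality is homeomorphic to one with positive Bakry--\'Emery Ricci curvature.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\noindent Throughout, manifolds are smooth and connected. A \emph{weighted metric} on a manifold $M$ is a pair $(g,f)$ consisting of a Riemannian metric and a smooth function. Its \emph{Bakry--\'Emery Ricci tensor} \cite{BE85} is
\[
\Ric_f\coloneqq\Ric_g+\nabla_g^2f ,
\]
and we call $(g,f)$ \emph{positive} if $\Ric_f>0$. Along a boundary with outward unit normal $\nu$ we write
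\[
\II(U,V)\coloneqq g(\nabla_U\nu,V),\qquad H_f\coloneqq\operatorname{tr}\II-\partial_\nu f .
\]
A boundary component is called \emph{convex} if $\II>0$.

The tensor $\Ric_f$ arises in the study of diffusions, of Ricci solitons and of collapsed Ricci limit spaces. On closed manifolds, many topological consequences of a lower Ricci bound extend to it. For instance, $\Ric_f>0$ forces the fundamental group to be finite \cite{Lot03,WW09}. Wei and Wylie \cite[Question 7.5]{WW09} asked whether a manifold with a complete weighted metric such that $\Ric_f\ge0$ and $f$ is bounded must admit a metric with $\Ric\ge0$. For closed manifolds of dimension at most three the answer is yes, by the weighted splitting theorem and geometrization. In high dimensions it is no, by recent work of Li \cite{Li26} on exotic spheres.

We settle the question in dimension four. Our main result is the following.

\begin{bigthm}\label{main}\leavevmode
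\begin{enumerate}
\item[\rm(1)] The K3 surface admits a positive weighted metric.
\item[\rm(2)] If a closed four-manifold $M$ admits a positive weighted metric, then so does $M\#K3$, for either orientation of $K3$.
\end{enumerate}
\end{bigthm}

\noindent Here are some consequences of Theorem \ref{main}.

\begin{bigcor}\label{cor}\leavevmode
\begin{enumerate}
\item[a)] Every connected sum of copies of $K3$, $\overline{K3}$, $\C P^2$, $\overline{\C P^2}$ and $S^2\times S^2$ admits a positive weighted metric.
\item[b)] Let $k\ge1$, $l\ge0$ and $(k,l)\neq(1,0)$. Then $\#_kK3\,\#\,\#_l(S^2\times S^2)$ admits a positive weighted metric, but no metric of nonnegative scalar curvature. In particular, the question of Wei and Wylie has a negative answer in dimension four.
\item[c)] Let $M$ be a closed simply connected smooth four-manifold which is non-spin or satisfies $b_2(M)\ge\frac{11}{8}|\sigma(M)|$. Then $M$ is homeomorphic to a manifold with a positive weighted metric.
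\end{enumerate}
\end{bigcor}

We compare these statements with earlier work.

\begin{remark}\leavevmode
\begin{enumerate}
\item[a)] Reiser--Tripaldi \cite{RT26} proved gluing, connected sum and surgery theorems for $\Ric_f>0$, and constructed positive weighted metrics on all closed simply connected spin five-manifolds. These manifolds all have metrics of positive scalar curvature. We use the gluing and connected sum theorems of \cite{RT26}.
\item[b)] Li \cite{Li26} constructed positive weighted metrics on homotopy spheres. Homotopy spheres without positive scalar curvature exist from dimension nine on \cite{Hit74a}. For the trivial group, Lemma \ref{lem:cap} below amounts to the existence of positive weighted metrics on twisted spheres, and we claim no novelty for it. To our knowledge, no closed four-manifold was known to admit a positive weighted metric but no metric of positive Ricci curvature.
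\item[c)] Sha--Yang \cite{SY93} showed that every closed simply connected four-manifold of positive scalar curvature is homeomorphic to one of positive Ricci curvature; see also \cite{Per97}. Corollary \ref{cor}\,c) adds the spin manifolds of nonzero signature in the weighted setting. If the $11/8$-conjecture holds, it covers every closed simply connected smooth four-manifold. We do not know whether every \emph{smooth structure} on such a manifold carries a positive weighted metric.
\item[d)] By compactness, our metrics satisfy $\Ric_f-\frac1q\dd f\otimes\dd f>0$ for all large $q$. Taking the trace, $u=e^{-f/q}$ satisfies $-q\Delta u+\mathrm R_gu>0$. So $g$ has positive spectral scalar curvature with coefficient $q$, and on $K3$ this forces $q>6$ by \cite[Theorem A(1)]{AFH26}. We do not estimate $q$ from above.
\end{enumerate}
\end{remark}

\subsection{Strategy of the proof}
Our starting point is the method of Antonelli--Frenck--Hanke \cite{AFH26} for the supercritical operator $-\gamma\Delta+\mathrm R$. They couple a conformal factor to a weight in such a way that the second derivatives cancel. They then solve the resulting pointwise inequality with a large multiple of a function, treating finitely many exceptional points by a local deformation. We use a tensorial form of this method. In dimension $n$, if $\tilde g=e^{2\varphi}g$ and $\tilde f=f+(n-2)\varphi$, then the Hessian of $\varphi$ drops out of the Bakry--\'Emery tensor and only $\Delta\varphi$ remains; see \eqref{eq:key}. A tensor inequality thus becomes a scalar one. Likewise, a large multiple of a convex function makes the geometry beyond a convex boundary irrelevant. This lets us fill in any convex boundary of the form $S^3/\Gamma$ with $\Gamma\subset SU(2)$.

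In dimension four these tools are not enough, because two-handles must be attached along essential circles. Our model for the core of a two-handle is Hamilton's cigar soliton. It can contract a circle of length $\ell$ only against a weight of slope less than $4\pi/\ell$. The weight therefore cannot be made large too early, and the proof has to keep track of a constant.

We view $K3$ as an elliptic surface with two fibres of type $\mathrm{II}^*$ and two of type $\mathrm{II}$, and cut it into three pieces,
\[
K3=P_0\cup N\cup P_\infty ,
\]
where $P_0$ and $P_\infty$ are neighbourhoods of the $\mathrm{II}^*$ fibres. On $P_0$ we collapse a circle action and apply the key identity on the orbit space. This gives a convex flat boundary at which the weight has arbitrarily small slope; see Section \ref{sec:first}. The piece $N$ fibres over an annulus. There we pass the two fibres of type $\mathrm{II}$ with the help of Ricci-flat ALG spaces. At the far end of $N$, the product of the slope and the length of the base circle is about $12$; see Section \ref{sec:middle}.

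The piece $P_\infty$ is a resolution of $(\D\times T^2)/\Z_6$. Putting a cigar metric on $\D$ would require this product to be below $4\pi/6$. Instead we contract only the boundary circle of a section, which is six times shorter than $\partial\D$. For this it suffices that
\[
12<4\pi .
\]
We attach a thin two-handle along this circle and keep the boundary convex. The new boundary is the Poincar\'e sphere, and we fill it in with the $E_8$ plumbing; see Section \ref{sec:last}.

The construction leaves out a ball in $P_0$. Filling it in gives Theorem \ref{main}(1). In Section \ref{sec:sum} we fill it in with a round hemisphere, and Theorem \ref{main}(2) follows from \cite{RT26}.

\section{Proof of Theorem \ref{main}(1)}

We glue weighted metrics by means of Theorem \ref{thm:glue}. Such a gluing changes the data only near the glued boundary component. We freely add constants to weights and rescale metrics, since neither operation changes $\Ric_f$.

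\subsection{The key identity and two gluing lemmas}
Let $(g,f)$ be a weighted metric in dimension $n$, and let $\tilde g=e^{2\varphi}g$. Recall that
\begin{align*}
\Ric_{\tilde g}&=\Ric_g-(n-2)(\nabla^2\varphi-\dd\varphi\otimes\dd\varphi)-(\Delta\varphi+(n-2)|\nabla\varphi|^2)g,\\
\nabla^2_{\tilde g}u&=\nabla^2u-\dd\varphi\otimes\dd u-\dd u\otimes\dd\varphi+\langle\nabla\varphi,\nabla u\rangle g .
\end{align*}
For $\tilde f=f+(n-2)\varphi$ we obtain the key identity
\begin{equation}\label{eq:key}
\widetilde{\Ric}_{\tilde f}=\Ric_f-\bigl(\Delta\varphi-\langle\nabla f,\nabla\varphi\rangle\bigr)g-(n-2)\,\dd\varphi\otimes\dd\varphi-\dd\varphi\otimes\dd f-\dd f\otimes\dd\varphi .
\end{equation}
In particular,
\begin{equation}\label{eq:key2}
\widetilde{\Ric}_{\tilde f}\ge\Ric_f-\bigl(\Delta\varphi+3|\nabla f||\nabla\varphi|+(n-2)|\nabla\varphi|^2\bigr)g .
\end{equation}
On the boundary we have
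\begin{equation}\label{eq:bdry}
\widetilde{\II}=e^{\varphi}(\II+\partial_\nu\varphi\,g),\qquad \widetilde H_{\tilde f}=e^{-\varphi}(H_f+\partial_\nu\varphi).
\end{equation}
Our first application is a weighted relative of the deformations in \cite{Ehr76}.

\begin{lemma}\label{lem:strict}
Let $(M^n,g,f)$ be compact with $\Ric_f\ge0$, and let $\partial_0M$ be a nonempty union of boundary components. There is a function $\varphi$, constant on $\partial_0M$, with $\varphi=0$ and $\partial_\nu\varphi>0$ on $\partial M\setminus\partial_0M$, such that $(e^{2\eps\varphi}g,f+(n-2)\eps\varphi)$ is positive for all small $\eps>0$.
\end{lemma}

\begin{proof}
Solve $\Delta\tau=\eta$ with $\tau=1$ on $\partial_0M$ and $\tau=0$ on the remaining components. For $\eta=0$ the Hopf lemma gives $\partial_\nu\tau<0$ on the latter, and this persists for a small $\eta>0$. Put $\varphi=1-e^{\lambda\tau}$. Then
\[
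-\Delta\varphi-3|\nabla f||\nabla\varphi|=\lambda e^{\lambda\tau}\bigl(\eta+\lambda|\nabla\tau|^2-3|\nabla f||\nabla\tau|\bigr),
\]
which is positive for large $\lambda$. Now apply \eqref{eq:key2} to $\eps\varphi$.
\end{proof}

For a finite subgroup $\Gamma\subset SU(2)$, let $U_\Gamma$ be the preimage of the closed unit ball under the minimal resolution of $\C^2/\Gamma$. This is a ball if $\Gamma$ is trivial, and a plumbing of type $A$, $D$ or $E$ otherwise.

\begin{lemma}\label{lem:cap}
Let $V$ be a compact four-manifold with a positive weighted metric. Suppose that a convex boundary component is identified with $\partial U_\Gamma$ by a diffeomorphism. Then $V\cup U_\Gamma$ has a positive weighted metric.
\end{lemma}

\begin{proof}
Let $g_0$ and $f_0$ be the metric and the weight on this component, and let $g_{\rm rd}$ be the unit round metric on $S^3/\Gamma$. Choose $\eta,R>0$ with $\eta g_0<2\II$ and $R^2g_{\rm rd}\ge(1+\eta)g_0$. On $[0,1]\times S^3/\Gamma$ consider $\dd t^2+g_t$ with the weight $(1-t)f_0+\Lambda(e^t-1)$, where
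\[
g_t=(1+\eta t)g_0+t^2\bigl(R^2g_{\rm rd}-(1+\eta)g_0\bigr).
\]
The Hessian $\nabla^2e^t=e^t(\dd t^2+\frac12\partial_tg_t)$ is positive definite. Hence this weighted metric is positive for large $\Lambda$. At $t=0$ it has $\II=-\frac\eta2g_0$ and $H_f=\Lambda+O(1)$, so it can be glued to $V$. The new boundary is convex and round of radius $R$, with constant weight and $H_f\ge-m$ for some $m>0$.

Next consider a paraboloid modelled on the Bryant soliton,
\[
\dd s^2+a^2g_{\rm rd},\qquad a=\sqrt{1+s},\qquad f=-s,\qquad s\in[0,T].
\]
The eigenvalues of $\Ric_f$ are $\frac3{4a^4}$ and $\frac3{2a^2}-\frac1{4a^4}$, so it is positive. At $s=0$ we have $\II=-\frac12g_{\rm rd}$ and $H_f=-\frac52$. By Theorem \ref{thm:flat}(1), rescaled large pieces of an ALE space give Ricci-flat metrics on $U_\Gamma$ whose boundary metrics tend to $g_{\rm rd}$, with $\II\to g_{\rm rd}$ and $\operatorname{tr}\II\to3$. We make such a piece positive by Lemma \ref{lem:strict} and glue it in at $s=0$, using Remark \ref{rem:close}.

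The boundary $s=T$ is convex with $H_f>1$. After rescaling it to radius $R$, we have $H_f>\sqrt{1+T}/R$. For large $T$ this exceeds $m$, and Theorem \ref{thm:glue} applies.
\end{proof}

Let $\zeta=e^{\pi i/3}$, and let $E=\C/\Z[\zeta]$ with its flat metric $g_E$. Let $Y$ be the mapping torus of multiplication by $\zeta$ on $E$, fibred over $\R/2\pi\Z\ni\theta$. A boundary component is \emph{of type $(w,b)$} if it is isometric to $(Y,w^2\dd\theta^2+b^2g_E)$ and the weight is constant on it.

For a metric $\dd t^2+w(t)^2\dd\theta^2+b(t)^2g_E$ and a weight $f(t)$, put
\[
p_1=\frac{w'}w,\qquad p_2=\frac{b'}b,\qquad m=f'-p_1-2p_2 .
\]
The eigenvalues of $\Ric_f$ are $m'-p_1^2-2p_2^2$ and $mp_i-p_i'$. So positivity is equivalent to
\begin{equation}\label{eq:ode}
m'>p_1^2+2p_2^2,\qquad p_1'<mp_1,\qquad p_2'<mp_2 .
\end{equation}
With respect to $\partial_t$, a slice has principal curvatures $p_1,p_2,p_2$ and $H_f=-m$.

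\begin{lemma}\label{lem:collar}
Given $0<m_0<m_1$ and $\eta>0$, there is $c>0$ with the following property. For $i=0,1$, let $V_i$ be compact, with a positive weighted metric and a boundary component of type $(w_i,b_i)$, where $w_1\ge e^\eta w_0$ and $b_1\ge e^\eta b_0$. Suppose that on these components
\[
\II>0,\quad H_f\ge-m_0\quad\text{for }V_0,\qquad\qquad \II\ge-cg,\quad H_f\ge m_1\quad\text{for }V_1 .
\]
Then $V_0\cup_YV_1$ has a positive weighted metric.
\end{lemma}

\begin{proof}
Choose $c$ with $2c<\eta m_0$ and $12c^2<m_0(m_1-m_0)$. On $[0,L]$ put
\[
p_i=\frac{\lambda_i}L+c\,e^{m_0(t-L)/2},\qquad m=m_0+2\int_0^t(p_1^2+2p_2^2),
\]
where the constants $\lambda_i$ are determined by $\int_0^Lp_1=\log(w_1/w_0)$ and $\int_0^Lp_2=\log(b_1/b_0)$. They are positive, because $2c/m_0<\eta$, and bounded as $L\to\infty$. Hence \eqref{eq:ode} holds. We have $p_i(L)>c$. As $L\to\infty$, we also have $p_i(0)\to0$ and
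\[
m(L)\le m_0+12c^2/m_0+O(1/L).
\]
For large $L$, Theorem \ref{thm:glue} applies at both ends of this collar.
\end{proof}

\subsection{Reduction to three pieces}\label{sec:reduction}
All K3 surfaces are diffeomorphic. We use the minimal elliptic surface $X\to\C P^1$ with Weierstrass equation
\[
y^2=x^3+s^5(s^2-1).
\]
It has fibres of type $\mathrm{II}^*$ at $s=0,\infty$ and of type $\mathrm{II}$ at $s=\pm1$. Elsewhere it is a flat $E$-bundle, with holonomy $\zeta^{\pm1}$ around each of the four singular fibres. The preimage of a small closed disc about $0$ or $\infty$ is diffeomorphic to the minimal resolution $P$ of
\[
(\D\times E)/\Z_6,\qquad \zeta\cdot(u,v)=(\zeta u,\zeta^{-1}v).
\]
This is the $\tilde E_8$ plumbing. The preimage of a small closed disc about $\pm1$ is diffeomorphic to the part $W$ of the elliptic surface $y^2=x^3+s$ lying over $\D$. Both $P$ and $W$ have boundary $Y$. We write $X=P_0\cup N\cup P_\infty$, where $P_0,P_\infty\cong P$ and $\partial N=\partial_0N\sqcup\partial_\infty N$.

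The next lemma shows that we need not keep track of gluing maps.

\begin{lemma}\label{lem:mcg}
Every diffeomorphism of $\partial P$ extends over $P$, and likewise for $W$.
\end{lemma}

\begin{proof}
We have $\pi_1(Y)=\Z[\zeta]\rtimes\Z$, and $1-\zeta$ is a unit in $\Z[\zeta]$. So $\Z[\zeta]$ is the commutator subgroup and $H_1(Y)=\Z$. An automorphism acting trivially on $H_1(Y)$ commutes with $\zeta$ on $\Z[\zeta]$, so it acts there by a power of $\zeta$. After composing with an inner automorphism, it fixes $\Z[\zeta]$ and multiplies the generator of $\Z$ by an element of $\Z[\zeta]$. It is then inner, again because $1-\zeta$ is a unit.

By Waldhausen's theorem \cite{Wal68}, homotopic diffeomorphisms of the Haken manifold $Y$ are isotopic. So $Y$ has at most two isotopy classes of diffeomorphisms, distinguished by the action on $H_1(Y)$. Complex conjugation is a diffeomorphism of $P$, and of $W$, which acts by $-1$ on $H_1$ of the boundary.
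\end{proof}

The following three propositions are proved in Sections \ref{sec:first}--\ref{sec:last}.

\begin{proposition}\label{prop:first}
For every $\mu>0$, the complement of an open ball in $P$ has a positive weighted metric such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\partial P$ is convex and of type $(w,b)$, with $w\le\mu b$ and $bH_f\ge-\mu$;
\item the boundary sphere is convex, with $H_f>0$, constant weight, and induced metric of positive Ricci curvature.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:middle}
There is $m_1>0$ such that, for every $c>0$, the manifold $N$ has a positive weighted metric such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\partial_0N$ is of some type $(w_1,b_1)$, with $\II\ge-cg$ and $H_f\ge m_1$;
\item $\partial_\infty N$ is convex and of some type $(w_2,b_2)$, with $w_2H_f>-2$.
\end{enumerate}
\end{proposition}

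\begin{proposition}\label{prop:last}
Let $V$ be compact, with a positive weighted metric and a convex boundary component of type $(w,b)$ on which $wH_f>-2$. Then $V\cup_YP$ has a positive weighted metric, which agrees with the given one near the other boundary components of $V$.
\end{proposition}

Let us deduce Theorem \ref{main}(1). Take $m_1$ from Proposition \ref{prop:middle}, and let $c$ be given by Lemma \ref{lem:collar} for $m_0=m_1/2$ and $\eta=1$. Fix a metric on $N$ for this $c$. Take a metric from Proposition \ref{prop:first}, and rescale it so that $b=b_1/e$. If $\mu$ is small, then $w\le w_1/e$ and $H_f\ge-m_0$ on $\partial P$. Lemma \ref{lem:collar} joins the two pieces, and Proposition \ref{prop:last} adds $P_\infty$. In view of Lemma \ref{lem:mcg}, we obtain the following statement.

\begin{proposition}\label{prop:punctured}
The complement of an open ball in $K3$ has a positive weighted metric whose boundary is as in Proposition \ref{prop:first}\,\textup{(ii)}.
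\end{proposition}

Lemma \ref{lem:cap}, with $\Gamma$ trivial, now proves Theorem \ref{main}(1). It remains to prove the three propositions.

\subsection{The first fibre of type \texorpdfstring{$\mathrm{II}^*$}{II*}}\label{sec:first}

\begin{proof}[Proof of Proposition \ref{prop:first}]
\emph{Step 1: the orbit space.}
Rotation of $\D$ induces a circle action on $P$. The orbifold $\Sigma=E/\Z_6$ has cone points $x_2,x_3,x_6$ of orders $2,3,6$. The proper transform $S_0$ of $\{0\}\times\Sigma$ is fixed by the action. Over $x_k$ lies a chain $S^k_1,\dots,S^k_{k-1}$ of $(-2)$-spheres starting at $S_0$. It is followed by the proper transform $S^k_k$ of the disc $\D\times\{x_k\}$. In toric coordinates one sees that consecutive curves meet in fixed points, and that the other points of $S^k_j$ have isotropy group $\Z_j$. The action is free away from these curves.

Choose disjoint invariant regular neighbourhoods
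\[
U_1\supset S_0,\qquad U_2\supset S^2_1\cap S^2_2,\qquad U_3\supset S^3_2,\qquad U_6\supset S^6_2\cup\dots\cup S^6_5 .
\]
Then $U_1$ is a disc bundle, $U_2$ is a ball, $U_3\cong U_{\Z_2}$ and $U_6\cong U_{\Z_5}$. Let $P'$ be the complement of their interiors. It is a Seifert circle bundle over a three-orbifold $Q$.

Before the resolution, the orbit space is $[0,1]\times\Sigma$, and the toric resolution replaces three boundary points by arcs. So the underlying space of $Q$ is a ball with four open balls removed. The singular set consists of three arcs, of orders $k=2,3,6$, joining the outer boundary to $\partial U_k/S^1$. This description determines $Q$ up to diffeomorphism, since each arc can be made short by pushing its inner sphere along it. We shall put a positive weighted metric on a model of $Q$.

\smallskip
\emph{Step 2: opening two cone angles.}
For small $\eps\ge0$, let $\sigma_\eps$ be the double of the triangle of constant curvature $\eps$ and area $\pi/2$ with angles
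\[
\pi/2,\qquad(1+\eps)\pi/3,\qquad(1+\eps)\pi/6 .
\]
These triangles depend smoothly on $\eps$. We regard $\sigma_\eps$ as a smooth family of cone metrics on $\Sigma$, using identifications that respect geodesic polar coordinates $(r,\vartheta)$, $\vartheta\in\R/2\pi\Z$, near the cone points.

Let $x_1\in\Sigma$ be a regular point, and put $v_k=(0,x_k)\in\R\times\Sigma$ for $k=1,3,6$. Let $\rho$ be a positive function on the complement of these three points which equals $\sqrt{t^2+r^2}$ near $v_k$ and equals $1$ outside small balls about them. We take it to be rotationally symmetric in these balls. We define a metric $h_\eps$ by patching the following models:
\begin{itemize}
\item $\dd t^2+\sigma_0$, which is used for $t\ge1$, near $v_1$, and near the upper half-lines $\{t>0\}\times\{x_k\}$, $k=3,6$;
\item $\dd t^2+\sigma_\eps$, which is used for $t\le-1$;
\item near $v_3$ and $v_6$, the cone $\dd t^2+\dd r^2+k^{-2}(1+\eps\lambda)^2r^2\dd\vartheta^2$, where $\lambda$ is a function of $t/\rho$, equal to $0$ for $t/\rho\ge\frac12$ and to $1$ for $t/\rho\le-\frac12$.
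\end{itemize}
The partition of unity is independent of $\eps$ and rotationally symmetric near the lines $\R\times\{x_k\}$. The first model does not contribute near the two lower half-lines.

Along the lower half-lines the cone angle is $2\pi(1+\eps)/k$. In the angular coordinate $(1+\eps)\vartheta/k$, the metric there is a smooth rotationally symmetric $O(\eps)$-perturbation of the Euclidean metric. Elsewhere $h_\eps$ is an orbifold metric. Near $v_k$ it is a cone $\dd\rho^2+\rho^2\tau$ whose link $\tau$ has curvature $K=1+O(\eps)$. Thus there is a constant $C_0$, independent of $\eps$, with
\begin{equation}\label{eq:C0}
\Ric_{h_\eps}\ge-C_0\eps\rho^{-2}h_\eps,\qquad K\ge1-C_0\eps .
\end{equation}

\smallskip
\emph{Step 3: the conformal change.}
Put $A=C_0+3$ and $\varphi=\varphi_0(t)-A\log\rho$. For $h_0$ we have $\Delta\log\rho=\rho^{-2}$ near $v_k$. So we can choose $\varphi_0''$ so negative on $[-2,2]$ that $-\Delta\varphi\ge A\rho^{-2}$ there. We further arrange that $\varphi_0'(2)=1$, that $\varphi_0''\le\frac12$ everywhere, and that $\varphi_0'(-T)=-1$ for some $T>2$. Let $\psi=\frac12(t+T)^2$.

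Finally, we cut off the functions $\varphi_0(t)$ and $\psi(t)$ so that they are constant near each $v_k$. If this is done in $\{\rho\le\rho_1\}$, their second derivatives change by $O(1/\rho_1)$. For small $\rho_1$ we therefore still have
\[
-\Delta\varphi\ge(A-1)\rho^{-2},\qquad\nabla^2\psi\ge-\rho^{-2}h_0\qquad\text{for }|t|\le2 .
\]
These choices do not depend on $\eps$. Passing from $h_0$ to $h_\eps$ changes the two left-hand sides by $O(\eps\rho^{-2})$.

On $[-T,2]\times\Sigma$ consider
\[
h=e^{2\eps\varphi}h_\eps,\qquad F=\eps(\varphi+\psi).
\]
By \eqref{eq:key2} with $n=3$,
\[
\Ric_F\ge\Ric_{h_\eps}+\eps\nabla^2\psi-\eps(\Delta\varphi)h_\eps-O(\eps^2\rho^{-2})h_\eps .
\]
For $|t|\le2$, the right-hand side is at least $\eps\rho^{-2}(1-O(\eps))h_\eps$ by \eqref{eq:C0}. For $t\le-1$ we have $\Ric_{h_\eps}+\eps\nabla^2\psi=\eps h_\eps$ and $\Delta\varphi\le\frac12$. So $(h,F)$ is positive for small $\eps$.

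By \eqref{eq:bdry}, the ends $t=2$ and $t=-T$ are convex, and $F$ is constant on both. The end $t=2$ is flat, with $H_F=O(\eps)$. The end $t=-T$ has positive Gauss curvature and $H_F>0$. We fix a small $\eps$.

\smallskip
\emph{Step 4: convex holes.}
We now replace each $v_k$ by a convex boundary component; compare \cite[Theorem B]{RT26}. Near $v_k$, with $s=\log\rho$, the metric has the form $e^{2u(s)}(\dd s^2+\tau)$, and $F=F(s)$. Put $p=u'$ and $q=-F'$. For any such pair,
\[
\Ric_F=(pq-2p'-q')\,\dd s^2+(K-p'-p^2-pq)\,\tau .
\]
So far $p=1-A\eps$ and $q=A\eps$. As $s$ decreases, we let $p$ decrease slowly while keeping $q+2p=2-A\eps$. The first coefficient is then $pq$. The second is at least
\[
K-(1-A\eps/2)^2-p'\ge3\eps-O(\eps^2)-p',
\]
which is positive if $p'$ is small.

Let $p$ reach $0$ at $s=s_1$, with $p'(s_1)>0$. Add to $q$ a small nonincreasing function which vanishes for $s\geq s_1+1$ and has negative derivative at $s_1$. Then both coefficients are positive up to and including $s_1$. We stop slightly below $s_1$. There $p<0$, so the new boundary is convex.

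Next we smooth the cone angles along the two lower half-lines by Lemma \ref{lem:edge}. The resulting orbifold fits the description in Step 1, so we identify it with $Q$. The end $t=2$ corresponds to $\partial P$, the end $t=-T$ to $\partial U_2$, and the hole at $v_k$ to $\partial U_k$. It carries a positive weighted metric $(h,F)$ with convex boundary, and the properties of the two ends listed in Step 3 still hold. The hole at $v_1$ is a round sphere on which $F$ is constant.

\smallskip
\emph{Step 5: the circle bundle.}
Choose a connection form $\omega$ on $P'\to Q$ which is flat over the end $t=2$, and whose curvature over the end $t=-T$ is a constant multiple of the area form. This constant is nonzero, because $\partial U_2=S^3$. Write $\Delta_F=\Delta-\langle\nabla F,\nabla\,\cdot\,\rangle$. As in Lemma \ref{lem:strict}, there is a function $\xi$ on $Q$ with $\Delta_F\xi<0$, such that $\xi=0$ on the hole at $v_1$, and $\xi=1$ and $\partial_\nu\xi>0$ on the rest of $\partial Q$. On $P'$ consider
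\[
g=h+\delta^2u^2\omega^2,\qquad u=1+\eta\xi,\qquad f=F .
\]
As $\delta\to0$, the terms involving $\dd\omega$ tend to zero uniformly in orthonormal frames. Thus $\Ric_f$ converges to the tensor with horizontal and vertical blocks
\[
\Ric_F-\frac{\nabla^2u}u\qquad\text{and}\qquad-\frac{\Delta_Fu}u .
\]
Similarly, $\II$ converges to the form with blocks $\II_Q$ and $\partial_\nu u/u$, and $H_f=H_F+\partial_\nu u/u$. So for small $\eta$, and then small $\delta$, the pair $(g,f)$ is positive. All boundary components except $\partial U_1$ are convex.

The component $\partial P$ is of type $(w,b)$, where $w=O(\delta)$, $b$ is bounded above and below independently of the parameters, and $H_f\ge-O(\eps)$. This gives (i) if $\eps$ and $\delta$ are small.

On $\partial U_2$ the weight is constant and $H_f>0$. The induced metric is a connection metric over a positively curved base, with short fibres of constant length and constant nonzero curvature form. So it has positive Ricci curvature, and (ii) holds.

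Let $\sigma$ be the round metric on the hole at $v_1$. On the disc bundle $U_1$ we use a constant weight and the metric
\[
\sigma+\dd s^2+2\delta^2\sin^2\bigl(s/(\sqrt2\,\delta)\bigr)\,\omega^2,\qquad0\le s\le\sqrt2\,\pi\delta/4 .
\]
For small $\delta$ it has positive Ricci curvature. Its boundary is isometric to the corresponding component of $\partial P'$, with principal curvatures $0,0,1/(\sqrt2\,\delta)$. So Theorem \ref{thm:glue} applies. Finally, we put $U_3$ and $U_6$ back by Lemma \ref{lem:cap}.
\end{proof}

\subsection{The two fibres of type \texorpdfstring{$\mathrm{II}$}{II}}\label{sec:middle}
We insert ALG spaces into a flat torus bundle, as is done for Ricci-flat metrics in \cite{CVZ20}. The new point is the construction of the weighted base.

\begin{proof}[Proof of Proposition \ref{prop:middle}]
We first construct an annulus $B$ with two holes and a weighted metric $(\sigma,F)$ on it with $\Ric_F=K\sigma+\nabla^2F\ge0$.

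\smallskip
\emph{Step 1: from a cylinder to a cone.}
Let $\sigma=\dd t^2+w(t)^2\dd\theta^2$ and $F=F(t)$, where
\[
w''=\chi F'w',\qquad F''=w''/w,\qquad0\le\chi(t)\le1 .
\]
The eigenvalues of $\Ric_F$ are $0$ and $(1-\chi)F'w'/w$. For $\chi=1$ and a small $\eta>0$, we take the steady soliton
\[
w'=\tfrac12(w^2-\eta^2),\qquad F'=w,
\]
with $w\searrow\eta$ as $t\to-\infty$. When $w'$ is slightly larger than $\frac13$, we switch $\chi$ off within a short interval. From then on $\sigma$ is a flat cone of total angle $2\delta=2\pi w'$, with radial coordinate $r=w/w'$, and $F'$ is constant. At the switch, $rF'=w^2/w'=2+\eta^2/w'$.

We rescale so that the switch is completed at $r=1$. For $r\ge1$ the weight is then
\[
F_0=\phi\,(r-1).
\]
We may assume that $\phi$ is as close to $2$, and $\delta>\pi/3$ as close to $\pi/3$, as we wish. As $t\to-\infty$, the geodesic curvature $w'/w$ tends to $0$, and $F'-w'/w$ tends to a positive constant. We call this constant $2m_1$.

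\smallskip
\emph{Step 2: from the cone to a cylinder.}
The cone consists of two copies of the sector $\{|y|\le x\tan\frac\delta2\}$. Replace each of them by
\[
\Omega=\bigl\{|y|\le\min\bigl(x\tan\tfrac\delta2,\,2\sin\tfrac\delta2\bigr),\ x\le3\bigr\},
\]
gluing the upper edge of each copy to the lower edge of the other. This leaves $\{r<2\}$ unchanged. It creates two cone points of angle $2\pi-\delta$ at $r=2$, and a geodesic boundary $\{x=3\}$ of length $8\sin\frac\delta2$.

On both copies of $\Omega$ let $F_1=3(x-1)-\frac1{20}$. This function is locally affine except along the two seams that run from the cone points towards smaller $r$. Near such a seam, use Euclidean coordinates $(s,z)$, where $s>0$ is the distance from the cone point along the seam. Then
\[
F_1=\mathrm{const}-3s\cos\tfrac\delta2+3|z|\sin\tfrac\delta2 .
\]
Replace $|z|$ by $s\,\beta(z/s)$, where $\beta$ is smooth, even and convex, and agrees with the absolute value outside a small interval. This function is convex for $s>0$. So $F_1$ becomes smooth and locally convex away from the cone points, and it changes arbitrarily little. Near each cone point it is homogeneous of degree one, up to a constant.

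We have $F_1<F_0$ on $\{r=1\}$. We also have $F_1>F_0$ on $\{r=\frac95\}$, because
\[
3\bigl(\tfrac95\cos\tfrac\pi6-1\bigr)-\tfrac1{20}>1.62>2\cdot\tfrac45 .
\]
Let $F$ be a regularized maximum of $F_0$ and $F_1$ on $\{1\le r\le\frac95\}$, and let $F=F_1$ beyond. Then $F$ is smooth and locally convex on the flat part, so $\Ric_F\ge0$. The boundary $\{x=3\}$ has length $2\pi w_2$ with $w_2$ close to $2/\pi$, and $H_F=-3$ there. Since $6/\pi<2$, we get
\begin{equation}\label{eq:twelve}
w_2H_F>-2 .
\end{equation}

\smallskip
\emph{Step 3: the holes.}
Rescale a small neighbourhood of a cone point by $1/\rho_0$. On $\{\frac12\le\rho\le2\}$ we then have
\[
\sigma=\dd\rho^2+\kappa^2\rho^2\dd\vartheta^2,\qquad\kappa=1-\frac\delta{2\pi}<\frac56,\qquad F=\mathrm{const}+\rho_0F^*,
\]
where $F^*$ is locally convex and independent of $\rho_0$.

Choose a small function $\xi(\rho)$ vanishing on $[1,2]$, with $\xi''$ positive and nonincreasing on $[\frac12,1)$. Then $|\xi|,|\xi'|\le\xi''$. Replace $\kappa\rho$ by $a=\kappa\rho-\xi$, where $\xi$ is so small that $a>0$ and $a'<\frac56$. The Gauss curvature becomes $\xi''/a$, and the Christoffel symbols change by $O(\xi'')$. Hence
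\[
K\sigma+\nabla^2F\ge(1/a-O(\rho_0))\,\xi''\sigma\ge0
\]
for small $\rho_0$. On $\{\frac12\le\rho\le\frac34\}$ the curvature has a positive lower bound. So, decreasing $\rho_0$, we may also cut off $F^*$ there to vanish near $\rho=\frac12$.

Remove $\{\rho<\frac12\}$ and undo the rescaling. Each of the two holes now has length $2\pi a_0$ for some $a_0>0$, and $F$ is constant near it. Its outward geodesic curvature is greater than $-5/(6a_0)$.

Finally, truncate the cylindrical end of Step 1 so far out that $\II\ge-\frac c2\sigma$ and $H_F\ge\frac32m_1$ on the new boundary. This defines $B$.

\smallskip
\emph{Step 4: the total space.}
Let $N'$ be obtained from $N$ by removing the interiors of the two copies of $W$. It is a flat $E$-bundle over $B$ with isometric holonomy. For $b>0$, the local product $\sigma+b^2g_E$ with weight $F$ has $\Ric_F\ge0$.

Apply Lemma \ref{lem:strict}, with $\partial_0N$ as the distinguished component. The function $\tau$ in its proof is pulled back from $B$, so $\varphi$ and the admissible range of $\eps$ do not depend on $b$. Fix a small $\eps$. By \eqref{eq:bdry} and \eqref{eq:twelve}, we obtain a positive weighted metric on $N'$ satisfying (i) and (ii). The two remaining boundary components are of type $(a_0,b)$, and there
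\begin{equation}\label{eq:hole}
\II+\frac5{6a_0}\,a_0^2\dd\theta^2>0,\qquad H_f+\frac5{6a_0}>0 .
\end{equation}
The local geometry is independent of $b$, and hence so are the margins in all these inequalities.

Now truncate the ALG space of Theorem \ref{thm:flat}(2) at $r=R$, and rescale it by $6a_0/(5R)$. This gives a Ricci-flat metric on $W$. Put $b=6a_0b_0/(5R)$. As $R\to\infty$, its boundary metric and second fundamental form differ from
\[
a_0^2\dd\theta^2+b^2g_E\qquad\text{and}\qquad\frac5{6a_0}\,a_0^2\dd\theta^2
\]
by errors tending to zero in $C^2$, measured with respect to the former metric. Fix a large $R$, and make the metric on $W$ positive by an arbitrarily small perturbation, using Lemma \ref{lem:strict}. By \eqref{eq:hole} and Remark \ref{rem:close}, we can glue a copy of $W$ into each hole. By Lemma \ref{lem:mcg}, the result is $N$.
\end{proof}

\subsection{The second fibre of type \texorpdfstring{$\mathrm{II}^*$}{II*}}\label{sec:last}

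\begin{proof}[Proof of Proposition \ref{prop:last}]
The disc $D=S^6_6\subset P$ is a section of the elliptic fibration. It meets the $\tilde E_8$ configuration transversally in one point, which lies on the last sphere of the longest arm. Let $Z$ be the union of a collar of $\partial P$ and a tubular neighbourhood of $D$. Then the closure of $P\setminus Z$ is the $E_8$ plumbing, that is, $U_\Gamma$ for the binary icosahedral group $\Gamma$. By Lemma \ref{lem:cap}, it is enough to construct a positive weighted metric on $V\cup_YZ$ whose new boundary component is convex.

Rescale $V$ so that its boundary component is of type $(1,b_V)$. Choose $1<m_0<m_1<\mu<2$ and $\eta>0$ such that $H_f\ge-m_0$ there and $e^\eta m_1<\mu$. Let $c$ be given by Lemma \ref{lem:collar}. It suffices to find a positive weighted metric on $Z$ such that $\partial Z\setminus\partial P$ is convex, and $\partial P$ is of some type $(w_Z,b_Z)$ with
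\begin{equation}\label{eq:goal}
w_ZH_f\ge\mu,\qquad w_Z\II\ge-cg,\qquad b_Z\ge b_Vw_Z .
\end{equation}
Indeed, Lemma \ref{lem:collar} then applies after rescaling to $w_Z=e^\eta$.

\smallskip
\emph{Step 1: the profile.}
We construct functions $w,b,f$ of $t\in(-\infty,S]$ such that $g_D=\dd t^2+w^2\dd\theta^2$ is a smooth metric on a plane with origin at $t=S$, and $g_D+b^2|\dd v|^2$, $v\in\C$, is positive with weight $f$.

On $[0,S]$ we perturb Hamilton's cigar \cite{Ham88}. With $s=S-t$, put
\[
w=\tanh s,\qquad f=-2(1-\eps)\log\cosh s,\qquad b=(\cosh s)^{-\eps'} .
\]
Choose $S$ and $\eps>0$ with $2(1-2\eps)\tanh^2S>\mu$. For $\eps'=0$, the tensor $\Ric_f$ equals $2\eps\cosh^{-2}(s)\,g_D$ in the directions of the plane. So it is positive there for small $\eps'\in(0,\eps)$. It is also positive in the directions of $\C$, since $p_2=\eps'\tanh s$ is nonnegative and decreasing in $t$, and $m>0$. At $t=0$ we have
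\[
wm\ge2(1-2\eps)\tanh^2S>\mu,\qquad p_1<0,\qquad0<p_2<\eps' .
\]

For $t\le0$, continue $w,b,m$ continuously by
\[
p_1=\beta^2,\qquad p_2=\beta,\qquad m'=3\beta^2,\qquad\text{where}\quad\beta=\frac{\beta_1}{4-t}.
\]
Since $\int_{-\infty}^0\beta^2=\beta_1^2/4$, we can choose $\beta_1\in(0,1)$, independently of $\eps'$, so small that $\inf_{t\le0}wm>\mu$. Then $m>1$. As $\beta'\le\beta/4$, the inequalities \eqref{eq:ode} hold.

Take $\eps'<\beta_1/4$. Then $p_1$ and $p_2$ jump downwards at $t=0$. We interpolate $p_1,p_2$ and $m'$ between the two sides with a monotone cutoff on a short interval. The derivative of the cutoff only lowers $p_i'$, the function $p_1^2+2p_2^2$ is convex, and $m$ and $w$ change arbitrarily little. So \eqref{eq:ode} is preserved. The resulting smooth profile satisfies
\begin{equation}\label{eq:profile}
wm>\mu\ \text{ and }\ p_1,p_2>0\quad\text{for }t\le-1,\qquad p_1,p_2,b\to0\quad\text{as }t\to-\infty .
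\end{equation}

\smallskip
\emph{Step 2: the handle.}
Identify $D$ with a large disc in this plane. Near $\partial P$, the normal bundle of $D$ is the flat line bundle which covers the flat $E$-bundle fibrewise. Extend its connection to a unitary connection over $D$ that is flat for $t\le-1$. Let $\rho$ be the radial coordinate in the fibres and $\omega$ the connection form. Let $\chi(t)\in[0,1]$ vanish for $t\le-4$ and equal $1$ for $t\ge-3$. For $\kappa>0$, put
\[
g=(1+\kappa\chi\rho^2)\,g_D+b^2(\dd\rho^2+\rho^2\omega^2).
\]
For $t\le-4$ this is locally the metric of Step 1. Along the zero section, the curvature of the connection does not contribute to the Ricci tensor, because it is skew-symmetric both in the base and in the fibre. So $\Ric_f$ there differs from its value in Step 1 by $O(\kappa)$. Fix $\kappa$ so small that $\Ric_f>0$ near the zero section.

Choose $\psi_1(t)$ vanishing for $t\ge-2$, with $\psi_1'<0$ and $(b^2\psi_1')'<0$ on $[-5,-3]$. Put $\psi=1+\kappa'\psi_1$, and consider the tube $\{\rho\le R\psi(t)\}$ over $\{t\ge-5\}$. For $t\ge-2$, the second fundamental form of its boundary is
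\[
b^{-1}R\,(\kappa g_D+b^2\omega^2)>0 .
\]
For $-5\le t\le-1$ the connection is flat, and by reflection symmetry the second fundamental form is diagonal. The principal curvature in the angular direction of the fibre is $(bR\psi)^{-1}+O(1)$. The other two are
\[
\frac Rb\bigl(\kappa\chi\psi-(b^2\psi')'\bigr)+O(R^2)\qquad\text{and}\qquad\frac Rb\bigl(\kappa\chi\psi-b^2\psi'p_1\bigr)+O(R^2).
\]
On $[-5,-3]$ both brackets are positive, by \eqref{eq:profile} and the choice of $\psi_1$. On $[-3,-1]$ they are positive if $\kappa'>0$ is small compared with $\kappa$. Fix such a $\kappa'$, and then a small $R$. The tube then has convex boundary, and $\Ric_f>0$ on it.

\smallskip
\emph{Step 3: flaring out.}
For $t\le-4$, the boundary of the tube is generated by a curve in the $(t,\rho)$-half-plane. Parametrize it by arclength in the direction of decreasing $t$, so that $\dot t=-\cos\alpha$ and $b\dot\rho=\sin\alpha$ with $\alpha\in(0,\frac\pi2)$. The principal curvatures of the hypersurface generated by any such curve are
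\[
p_2\sin\alpha-\dot\alpha,\qquad p_1\sin\alpha,\qquad p_2\sin\alpha+\frac{\cos\alpha}{b\rho}.
\]
So, for $0<\alpha\le\frac\pi2$, it is convex if and only if $\dot\alpha<p_2\sin\alpha$.

We continue the curve beyond $t=-5$. After a short interpolation that preserves this inequality, we impose $\dot\alpha=\frac12p_2\sin\alpha$. Then $b\sin^2\alpha$ is constant. Since $b\to0$ as $t\to-\infty$, the coordinate $t$ stays bounded. Hence $\dot\alpha$ has a positive lower bound, and $\alpha$ reaches $\frac\pi2$ after finite length. Shortly before that we slow $\alpha$ down, so that it passes smoothly into the constant $\frac\pi2$. The hypersurface remains convex, and it coincides with a slice $\{t=t_0\}$ for $\rho\ge\rho_1$, for some $t_0$ and $\rho_1$.

Choose $-T<t_0$ so far out that $wp_1,wp_2\le c$ at $t=-T$. Take the region above $\{t=-T\}$ bounded by our hypersurface, and divide its part $\{t\le t_0\}$ fibrewise by the lattice $\Lambda\Z[\zeta]$, where $\Lambda>2\rho_1$. The result is $Z$. Its boundary component $\{t=-T\}$ is of type $(w(-T),\Lambda b(-T))$ and has $H_f=m$. By \eqref{eq:profile}, the conditions \eqref{eq:goal} hold for large $\Lambda$.
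\end{proof}

This completes the proof of Theorem \ref{main}(1).\hfill$\Box$

\section{Proofs of Theorem \ref{main}(2) and Corollary \ref{cor}}\label{sec:sum}

Reiser--Tripaldi call a positive weighted metric a \emph{weighted core metric} if it contains an isometrically embedded unit round hemisphere, of full dimension, on which the weight is constant. This extends a notion of Burdick \cite{Bur19}, which goes back to \cite{Per97}. We use the following result.

\begin{theorem}[{\cite[Theorem B]{RT26}}]\label{thm:sum}
Let $M_0,\dots,M_l$ be closed manifolds of the same dimension. If $M_0$ admits a positive weighted metric and $M_1,\dots,M_l$ admit weighted core metrics, then $M_0\#\cdots\#M_l$ admits a positive weighted metric.
\end{theorem}

The definition does not involve an orientation. So Theorem \ref{main}(2) follows from the next proposition. Its proof turns an isotopy into a collar, as in \cite[Section 2]{RT26}.

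\begin{proposition}\label{prop:core}
The K3 surface admits a weighted core metric.
\end{proposition}

\begin{proof}
Let $\gamma_0$ be the boundary metric in Proposition \ref{prop:punctured}. By Hamilton's theorem \cite{Ham82}, there is a smooth path $\gamma_s$, $s\in[0,1]$, of metrics of positive Ricci curvature on $S^3$ ending at a round metric. Appending a rescaling, we may assume that $\partial_s\gamma_s>0$ at $s=1$. On $[0,L]\times S^3$ consider
\[
\dd t^2+\gamma_{t/L},\qquad f=\Lambda\,(t/L-2)^2 .
\]
There are constants $a,C>0$, independent of $L$ and $\Lambda$, such that for unit vectors $U$ tangent to $S^3$,
\[
\Ric_f(\partial_t,\partial_t)\ge\frac{2\Lambda-C}{L^2},\qquad|\Ric_f(\partial_t,U)|\le\frac CL,\qquad\Ric_f(U,U)\ge a-\frac{C(1+\Lambda)}{L^2}.
\]
So the collar is positive if we first choose $\Lambda$ large, and then $L$ large.

At $t=0$, both $\II$ and $H_f$ are $O(1/L)$. So for large $L$ the collar can be glued to the manifold of Proposition \ref{prop:punctured}. The new boundary is round and convex, with constant weight and $H_f>0$. We glue in a round spherical cap, with constant weight, which is slightly larger than a hemisphere. The gluing does not affect the hemisphere, and we rescale it to radius one. Every diffeomorphism of $S^3$ extends over the ball \cite{Cer68}, so the resulting manifold is $K3$.
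\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The manifolds $\C P^2$ and $S^2\times S^2$ admit core metrics with constant weight; see the discussion following Theorem B in \cite{RT26} and the references there. So a) follows from Proposition \ref{prop:core} and Theorem \ref{thm:sum}.

The manifolds in b) are simply connected and spin, with signature $-16k\ne0$. By the Lichnerowicz formula, a metric of nonnegative scalar curvature on one of them would have a parallel spinor and would be hyperk\"ahler. The manifold would then be a K3 surface \cite{Hit74b}. This is impossible, since $b_2=22k+2l\neq22$.

For c), the theorems of Donaldson \cite{Don83} and Rokhlin, together with the classification of indefinite forms, show that the intersection form of $M$ is that of a connected sum as in a). In the spin case, the inequality $b_2\ge\frac{11}8|\sigma|$ provides three hyperbolic summands for each pair of $E_8$ summands. Freedman's theorem \cite{Fre82} gives the homeomorphism.
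\end{proof}

\appendix

\section{Gluing and Ricci-flat models}

We state the results from the literature that are used throughout the construction. The first is the weighted version of Perelman's gluing theorem \cite{Per97}. As noted in \cite{RT26}, it was obtained independently by Ketterer.

\begin{theorem}[{\cite[Theorem A]{RT26}}]\label{thm:glue}
Let $V_1,V_2$ be compact manifolds with positive weighted metrics $(g_i,f_i)$. Let $\Phi$ be an isometry from a boundary component of $V_1$ to one of $V_2$, with $f_1=f_2\circ\Phi$. If
\[
\II_1+\Phi^*\II_2\ge0\qquad\text{and}\qquad H_{f_1}+H_{f_2}\circ\Phi\ge0,
\]
then $V_1\cup_\Phi V_2$ has a positive weighted metric which agrees with the given ones outside an arbitrarily small neighbourhood of the glued boundary.
\end{theorem}

\begin{remark}\label{rem:close}
If both inequalities are strict, it is enough that $\Phi$ be an isometry up to a $C^2$-small error, where the smallness depends only on $V_1$ and on the margins. Indeed, extend the error over a collar of $V_1$ with a fixed cutoff function, and add it to $g_1$.
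\end{remark}

\begin{theorem}\label{thm:flat}\leavevmode
\begin{enumerate}
\item[\rm(1)] {\rm(\cite{Kro89}; see also \cite[Section 8.2]{Joy00}.)} For a finite group $\Gamma\subset SU(2)$, the minimal resolution of $\C^2/\Gamma$ has a Ricci-flat metric $g$ such that $|\nabla^j(g-g_0)|=O(r^{-4-j})$ for all $j$ as $r\to\infty$. Here $g_0$ is the flat metric of $\C^2/\Gamma$.
\item[\rm(2)] {\rm(\cite[Theorems 1.3 and 1.5]{Hei12}.)} The elliptic surface $y^2=x^3+s$ over $\C$, which is the complement of a fibre of type $\mathrm{II}^*$ in a rational elliptic surface, has a complete Ricci-flat metric $g$ with the following property. There are $b_0,\delta>0$ and a fibre-preserving identification of its end with $(R_0,\infty)\times Y$ such that $|\nabla^j(g-g_0)|=O(r^{-\delta-j})$ for all $j$, where
\[
g_0=\dd r^2+(\tfrac56r)^2\dd\theta^2+b_0^2g_E .
\]
\end{enumerate}
\end{theorem}

\section{Smoothing a cone angle}

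Smoothing a cone angle less than $2\pi$ is a standard operation for positive Ricci curvature. We include the weighted statement needed in Section \ref{sec:first}.

\begin{lemma}\label{lem:edge}
Let $h_B+r^2\dd\vartheta^2$, $\vartheta\in\R/2\pi\Z$, be a smooth rotationally symmetric metric on a neighbourhood of its axis $\{r=0\}$ in a three-manifold with boundary. Suppose that the axis is a compact arc with endpoints on the boundary. Let $F$ be a smooth invariant function with $\Ric_F>0$, and let $0<\kappa<1$.

Then the singular metric $h_B+\kappa^2r^2\dd\vartheta^2$ can be modified in an arbitrarily small neighbourhood of the axis to a smooth metric with $\Ric_F>0$. The principal curvatures and the Gauss curvature of the boundary decrease by an arbitrarily small amount.
\end{lemma}

\begin{proof}
Consider $h_B+\chi(r)^2\dd\vartheta^2$, and put $\Theta=r\chi'/\chi$. The two blocks of $\Ric_F$ are
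\[
\Ric_{h_B}+\nabla^2F-\Theta\,\frac{\nabla^2r}r-\frac{\chi''}\chi\,\dd r\otimes\dd r,\qquad-\Theta\,\frac{\Delta r-\langle\nabla F,\nabla r\rangle}r-\frac{\chi''}\chi|\nabla r|^2 ,
\]
where derivatives refer to $h_B$. The factors multiplying $\Theta$ are bounded, because the given metric and $F$ are smooth. The same structure appears in the Gauss curvature of the boundary. The angular principal curvature is multiplied by $\Theta$, and the other one is unchanged. So, given $\eta,r_0>0$, it suffices to find $\chi$ with
\[
\chi=r\ \text{ near }0,\qquad\chi=\kappa r\ \text{ for }r\ge r_0,\qquad|\Theta-1|\le\eta,\qquad\chi''\le\eta\chi .
\]
Let $\chi_1$ be concave, equal to $r$ near $0$, with $\chi_1'=\kappa$ for $r\ge1$ and $|r\chi_1''|\le\kappa\eta/2$. Such a function exists because $\int_0^1\dd r/r$ diverges. Then $0\le\chi_1-r\chi_1'\le\kappa\eta r/2$, so $|r\chi_1'/\chi_1-1|\le\eta/2$. The function $\lambda\chi_1(r/\lambda)$ has the same property, and it equals $\kappa r+\lambda d$ for $r\ge\lambda$, where $d$ is a constant. Cut off $\lambda d$ on $[r_0/2,r_0]$. For small $\lambda$, this gives the required function $\chi$.
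\end{proof}

\end{document}
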